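\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Blow-up in Allen--Cahn systems]{The critical exponent for blow-up in Allen--Cahn systems with unequal diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the gradient system $u_t=D\Delta u-W_u(u)$ in dimension $n\ge3$, for positive diagonal matrices $D$ and smooth confining potentials $W\ge0$ that grow like $|u|^{p+1}$. We show that the critical exponent for global regularity is
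\[
p_*=\max\Big\{3,\frac{n+2}{n-2}\Big\}.
\]
For $p\le p_*$ all solutions are global. For every $p>p_*$ there is a system of two equations with a solution that starts from smooth compactly supported data and blows up in finite time. Moreover, for large $p$ and $n+3$ equations, blow-up can occur with any two distinct diffusion coefficients, however close.
\end{abstract}

\maketitle

\section{Introduction and description of the main results}

This paper concerns the global regularity problem for the parabolic Allen--Cahn system
\begin{equation}\label{AC}
u_t=D\Delta u-W_u(u),\qquad u:\Omega\times[0,T)\to\R^m,
\end{equation}
where $D=\diag(d_1,\dots,d_m)$ has positive entries and $W_u$ is the gradient of a potential $W$. Throughout, $n\ge3$ and $\Omega$ is either $\R^n$ or a smooth bounded domain in $\R^n$. In the second case we impose $u=0$ on $\partial\Omega$.

Equation \eqref{AC} is the $L^2$ gradient flow of the energy
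\[
J(u)=\int_\Omega\Big(\frac12\sum_{i=1}^m d_i|\nabla u_i|^2+W(u)\Big)\,dx .
\]
We work with confining potentials of polynomial growth:
\begin{enumerate}
\item[H1.] $W\in C^\infty(\R^m;[0,\infty))$ and $W(0)=0$.
\item[H2.] There are $p>1$ and $c,C,R_0>0$ such that
\[
u\cdot W_u(u)\ge c|u|^{p+1},\qquad |W_u(u)|\le C|u|^p\qquad\text{for }|u|\ge R_0 .
\]
\end{enumerate}
Each initial value $u_0\in C_c^\infty(\Omega;\R^m)$ determines a unique maximal classical solution \cite{Henry}. It is bounded together with its derivatives on $\overline\Omega\times[0,T']$ for every $T'<T$, it vanishes at spatial infinity, and it satisfies
\begin{equation}\label{energy}
J(u(t))+\int_0^t\!\!\int_\Omega|u_t|^2=J(u_0).
\end{equation}
If $T<\infty$, then $u$ is unbounded and we say that it \emph{blows up}. The problem we address is the following.

\smallskip
\emph{For which $p$ and $D$ can a solution of \eqref{AC} blow up under H1 and H2?}
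\smallskip

In the scalar case $m=1$, and more generally when $d_1=\dots=d_m$, blow-up never occurs. Indeed, $|u|^2$ is then a subsolution of a heat equation wherever $|u|\ge R_0$. For unequal coefficients this argument is lost. The earlier work falls into two groups.

The first group deals with existence and long time behavior. For $p<\frac{n+2}{n-2}$ the energy gives global regularity by classical methods \cite{Henry,BV}. For larger $p$ there are global weak solutions, whose dynamics has been studied through trajectory attractors because uniqueness and smoothness were not available \cite{CV}. More is known for monotone nonlinearities, which here means semiconvex $W$. We refer to Kostianko, Sun and Zelik \cite{KSZ}, who also point out how little is known about general supercritical systems.

The second group consists of examples of singularities in related equations:
\begin{itemize}
\item Unequal diffusion can cause blow-up in systems whose kinetics has only bounded orbits \cite{MNY}, and in systems that dissipate mass \cite{PS}. See \cite[Section 33]{QS} and \cite{QS2} for more on diffusion-induced blow-up. There is also numerical evidence of blow-up for the complex Ginzburg--Landau equation \cite{BRW}.
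\item Tao \cite{Tao1,Tao2} constructed blow-up for energy-supercritical wave and Schr\"odinger systems with positive potentials. His examples have many components, and the Schr\"odinger example has a forcing term.
\end{itemize}
None of these examples is of the form \eqref{AC} with H1 and H2, and to our knowledge the problem above was open for $p>\frac{n+2}{n-2}$.

Our examples depend only on the behavior of $W$ at infinity.

\begin{definition}
A \emph{model potential of degree $p+1$} is a function $W_\infty$ which is smooth and positive on $\R^m\setminus\{0\}$ and satisfies $W_\infty(\lambda u)=\lambda^{p+1}W_\infty(u)$ for $\lambda\ge0$. We say that $W$ is \emph{modelled on} $W_\infty$ if it satisfies H1 and equals $W_\infty$ outside a compact set.
\end{definition}

By Euler's identity such a $W$ satisfies H2. The main theorem identifies the critical exponent.

\begin{theorem}\label{main}
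Let $p_*=\max\{3,\frac{n+2}{n-2}\}$, that is, $p_*=5$ for $n=3$ and $p_*=3$ for $n\ge4$.
\begin{enumerate}
\item[(i)] If H1 and H2 hold with $p\le p_*$, then for all $m$, $D$ and $u_0\in C_c^\infty(\Omega;\R^m)$ the solution of \eqref{AC} is global.
\item[(ii)] Let $p>p_*$ and $m=2$. There is $\e_*=\e_*(n,p)>0$ such that, if $d_2/d_1<\e_*$, then some model potential $W_\infty$ of degree $p+1$ has the following property. For every $W$ modelled on $W_\infty$ and every $\Omega$, there is $u_0\in C_c^\infty(\Omega;\R^m)$ whose solution blows up at a finite time $T$, with
\begin{equation}\label{rate}
0<\lim_{t\uparrow T}\,(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}<\infty .
\end{equation}
\end{enumerate}
\end{theorem}

The number of equations in (ii) is the smallest possible. For $n\ge5$ the threshold lies strictly above the energy-critical exponent; in particular, quartic potentials give global regularity in every dimension. Our second result shows that no condition of closeness of the $d_i$, short of equality, excludes blow-up for all $p$.

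\begin{theorem}\label{main2}
Let $m=n+3$ and $D=\diag(d_1,\dots,d_1,d_2)$ with $d_1\ne d_2$. There is $p_0=p_0(n,d_2/d_1)$ such that for every $p\ge p_0$ some model potential of degree $p+1$ has the property stated in Theorem \ref{main}(ii).
\end{theorem}

Joining $\prod_i|u-a_i|^2$ to $W_\infty$ with a cut-off function gives examples of phase transition type.

\begin{corollary}
Let $p>p_*$ and let $a_1=0,a_2,\dots,a_N$ be distinct points of $\R^2$. There is a potential satisfying H1 and H2, with nondegenerate zeros exactly at the $a_i$, for which \eqref{AC} has a solution that blows up for some $D$. For the same potential and $D=I$, all solutions are bounded.
\end{corollary}

\begin{remark}
The potentials that we construct are smooth, but we do not show that they can be taken polynomial. We also make no claim that the blow-up persists for an open set of initial data.
\end{remark}

As in \cite{PS,Tao1,Tao2}, we choose the singular solution first and the nonlinearity afterwards. The reduction, through Euler's identity, to equations that no longer contain the potential is taken from Tao's papers. There the remaining constraints are solved by Nash's embedding theorem, which needs many components. With two components we solve them instead as an underdetermined system of ordinary differential equations, using two very different diffusion rates. Near the singular point the slow component obeys a focusing equation, while the fast component keeps the potential positive. The fast component is supplied by the slow one in an outer shell, and diffusion carries it back to the center.

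In Section \ref{s:reg} we prove the first part of Theorem \ref{main}. Sections \ref{s:two} and \ref{s:any} construct self-similar solutions in the settings of Theorem \ref{main}(ii) and Theorem \ref{main2}, respectively. These solutions have infinite energy. In Section \ref{s:loc} we show that each of them describes the singularity of a solution with compactly supported data, which completes both proofs.

\section{Regularity of the solution for $p\le p_*$}\label{s:reg}

We use the following form of the Krylov--Safonov estimate \cite{KS}.

\begin{proposition}\label{KS}
Let $z\in W^{2,1}_{n+1,\rm loc}(\R^n\times(0,T))$ be bounded and solve $z_t-\mu\Delta z=\varphi$, where $\varphi$ is bounded and $\mu$ is measurable with $0<d_-\le\mu\le d_+$. Then $z(\cdot,t)$ is bounded in $C^\gamma(\R^n)$ uniformly for $t\in[T/2,T)$, for some $\gamma=\gamma(n,d_-,d_+)\in(0,1)$.
\end{proposition}

Let $u$ be a maximal solution of \eqref{AC}, extended by zero outside $\Omega$. Put $N=|u|^2$ and $Z=Du\cdot u$. Both $Z$ and $\nabla Z$ vanish on $\partial\Omega$, so $Z$ is $C^{1,1}$ in $x$. By H2 there is $C_1\ge0$ such that
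\begin{equation}\label{mass}
N_t-\Delta Z=-2\sum_i d_i|\nabla u_i|^2-2u\cdot W_u(u)\le C_1\quad\text{a.e. in }\R^n\times(0,T).
\end{equation}
The next lemma adapts the method of Kanel' \cite{Kanel} for quadratic systems with mass control, with the additional unknown introduced by Fellner, Morgan and Tang \cite{FMT}. See also \cite{CGV,Sou} for such systems.

\begin{lemma}\label{morrey}
If $T<\infty$, there are $\gamma=\gamma(n,D)\in(0,1)$ and $C$ such that
\[
\int_{B_\lambda(x)}|u(\cdot,t)|^2\le C\lambda^{n-2+\gamma}\qquad\text{for }x\in\R^n,\ 0<\lambda\le1,\ T/2\le t<T.
\]
\end{lemma}

\begin{proof}
Let $h$ solve $h_t-\Delta h=C_1-N_t+\Delta Z$ on $\R^n$ with $h(\cdot,0)=0$. The right side is nonnegative, and it is bounded on $\R^n\times[0,T']$ for each $T'<T$. Hence $h\ge0$ is bounded on these sets and belongs to $W^{2,1}_{n+1,\rm loc}$. Set $z=\int_0^t(Z+h)\,dt'$. Integrating $(N+h)_t-\Delta(Z+h)=C_1$ in time gives
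\begin{equation}\label{Nz}
0\le N+h=\Delta z+\varphi,\qquad \varphi=|u_0|^2+C_1t .
\end{equation}
We have $Z+h=\mu(N+h)$ for a measurable $\mu$ with values between $d_-=\min\{1,d_1,\dots,d_m\}$ and $d_+=\max\{1,d_1,\dots,d_m\}$. Therefore
\[
z_t=\mu(\Delta z+\varphi)\le d_+(\Delta z+\varphi).
\]
The maximum principle gives $0\le z\le d_+T\|\varphi\|_\infty$, so Proposition \ref{KS} applies to $z$. Let $\chi\ge0$ be a cut-off function supported in $B_{2\lambda}(x)$, equal to $1$ on $B_\lambda(x)$, with $|\Delta\chi|\le C\lambda^{-2}$. By \eqref{Nz},
\[
\int N\chi\le\int\big(z-z(x,t)\big)\Delta\chi+C\lambda^n\le C\lambda^{n-2+\gamma}.\qedhere
\]
\end{proof}

\begin{theorem}[First part of Theorem \ref{main}]
If H1 and H2 hold with $p\le p_*$, then $T=\infty$.
\end{theorem}

\begin{proof}
Suppose $T<\infty$. We rescale at maximum points, as in \cite{Giga}. Choose $(x_j,t_j)$ with $t_j\to T$ and
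\[
M_j:=|u(x_j,t_j)|=\max_{t\le t_j}\|u(t)\|_\infty\to\infty .
\]
Put $\lambda_j=M_j^{-(p-1)/2}$ and $u^j(x,t)=M_j^{-1}u(x_j+\lambda_jx,\,t_j+\lambda_j^2t)$. For $-2\le t\le0$ we have $|u^j|\le1$, and $|u^j_t-D\Delta u^j|\le C$ in the rescaled domain. The rescaled domains are uniformly smooth. By the H\"older estimates up to the boundary for the heat equation, a subsequence converges locally uniformly on $\R^n\times[-1,0]$ to a map $u^\infty$ with $|u^\infty(0,0)|=1$.

If $p\le3$, Lemma \ref{morrey} gives
\begin{equation}\label{gain}
\int_{B_1}|u^j(\cdot,0)|^2\le CM_j^{-2}\lambda_j^{\gamma-2}=CM_j^{-2+(2-\gamma)(p-1)/2}\to0,
\end{equation}
which is a contradiction.

If $p\le\frac{n+2}{n-2}$, then $M_j^{-2}\lambda_j^{2-n}\le1$ for large $j$. Thus \eqref{energy} gives
\[
\int_{\R^n}|\nabla u^j(\cdot,0)|^2\le C,\qquad
\int_{-1}^0\!\int_{\R^n}|u^j_t|^2\le\int_{t_j-\lambda_j^2}^{t_j}\int_\Omega|u_t|^2\to0 .
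\]
So $u^\infty$ is independent of $t$, and it belongs to $L^{2n/(n-2)}(\R^n)$ by Sobolev's inequality. Passing to the limit in the rescaled form of \eqref{mass}, we find that $Du^\infty\cdot u^\infty$ is subharmonic. A nonnegative subharmonic function in $L^{n/(n-2)}(\R^n)$ vanishes, again a contradiction.
\end{proof}

\begin{remark}
The limit \eqref{gain} holds whenever $p<1+\frac4{2-\gamma}$, a range slightly larger than $p\le3$. So for $n\ge4$ no single $D$ admits blow-up for all $p>p_*$.
\end{remark}

\section{Existence of a self-similar profile for $p>p_*$}\label{s:two}

In the rest of the paper $y\in\R^n$, $r=|y|$, a prime denotes $\partial_r$, and
\[
q=p+1,\qquad \kappa=\frac2{p-1},\qquad \Lambda=r\partial_r+\kappa,\qquad \jr=(1+r^2)^{1/2},\qquad \ell=\jr^{-\kappa}.
\]
Note that $\kappa p=\kappa+2$ and $\ell^{p-1}=\jr^{-2}$. The assumption $p>p_*$ means
\begin{equation}\label{range}
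\kappa<1\qquad\text{and}\qquad a:=n-2-2\kappa>0 .
\end{equation}
We write $\mathcal S$ for the class of smooth functions of $s=r^2/(1+r^2)\in[0,1]$. Its elements are smooth in $\varrho=r^2$ up to $r=0$, and smooth in $\sigma=r^{-2}$ up to $r=\infty$.

\begin{definition}
A \emph{profile} for $D$ and a model potential $W_\infty$ of degree $q$ is a smooth map $U:\R^n\to\R^m$, $U\not\equiv0$, such that $|U|\le C\ell$ and
\[
D\Delta U-\tfrac12\Lambda U=\nabla W_\infty(U).
\]
\end{definition}

For a profile, $(T-t)^{-\kappa/2}U(x/\sqrt{T-t})$ solves \eqref{AC} on $\R^n$ with potential $W_\infty$. By a dilation in $y$, the existence of a profile is unaffected when $D$ is multiplied by a positive constant.

We first eliminate the potential. Given parameters $\delta,\e\ge0$ and radial functions $v,w$, set
\[
F=\Delta v-\tfrac\delta2\Lambda v,\qquad G=\e\Delta w-\tfrac12\Lambda w,
\]
and consider the system
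\begin{equation}\label{C}
qE=vF+wG,\qquad E'=v'F+w'G .
\end{equation}
We call a solution $(v,w,E)$ \emph{admissible} if $v/\ell$, $w/\ell$ and $E/\ell^q$ belong to $\mathcal S$ and
\begin{equation}\label{adm}
v/\ell>0,\quad w/\ell>0,\quad E/\ell^q>0,\quad \partial_s(v/w)>0\qquad\text{for }0\le s\le1 .
\end{equation}

\begin{lemma}\label{potential}
Suppose \eqref{C} has an admissible solution with $\delta,\e>0$. If $d_2/d_1=\delta\e$, then $D=\diag(d_1,d_2)$ has a profile for some model potential of degree $q$.
\end{lemma}

\begin{proof}
As $s$ runs through $[0,1]$, the direction of $(v,w)$ traces a closed arc of the unit circle diffeomorphically, and $E/|(v,w)|^q$ is smooth and positive. Extending this function to the whole circle gives a model potential $\widetilde W$ with $\widetilde W(v,w)=E$ for all $r$. By Euler's identity and the chain rule, \eqref{C} also holds with $\nabla\widetilde W(v,w)$ in place of $(F,G)$. The vectors $(v,w)$ and $(v',w')$ are independent for $r>0$, so $(F,G)=\nabla\widetilde W(v,w)$. Hence $U=(\sqrt\delta\,v,w)$ is a profile for $\diag(1/\delta,\e)$ and $W_\infty(u)=\widetilde W(u_1/\sqrt\delta,u_2)$.
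\end{proof}

Near $r=\infty$ we use the unknowns $X=r^\kappa v$, $Y=r^\kappa w$, $P=r^{2\kappa+2}E$. With $b=\kappa(n-2-\kappa)$, let
\[
\mathcal A=(r\partial_r)^2+a\,r\partial_r-b=4\sigma^2\partial_\sigma^2+(4-2a)\sigma\partial_\sigma-b .
\]
Then
\[
f:=r^{\kappa+2}F=\mathcal AX+\delta X_\sigma,\qquad g:=r^{\kappa+2}G=\e\mathcal AY+Y_\sigma,
\]
and, since $q\kappa=2\kappa+2$, the system \eqref{C} becomes
\begin{equation}\label{Cinf}
qP=Xf+Yg,\qquad P_\sigma=X_\sigma f+Y_\sigma g .
\end{equation}

There are three unknowns and two equations, and we use this freedom in two ways. If $v$ is prescribed and $\e=0$, then \eqref{Cinf} reads
\begin{equation}\label{givenv}
Y_\sigma=\frac{qP-Xf}{Y},\qquad P_\sigma=X_\sigma f+Y_\sigma^2 .
\end{equation}
As long as $Y>0$, this is a regular system for $(Y,P)$, up to and including $\sigma=0$. If instead $w$ is prescribed, then $G$ is known and $F=(qE-wG)/v$. As long as $v>0$, this makes \eqref{C} a regular system for $(v,v',E)$ on $0<r<\infty$. The next lemma treats its two singular endpoints.

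\begin{lemma}\label{ivp}
\begin{enumerate}
\item[(a)] Let $w$ be smooth in $\varrho\in[0,1]$. Given $v>0$ and $E$ at $\varrho=0$, the system \eqref{C} has a unique local solution $(v,E)$ that is smooth in $\varrho$.
\item[(b)] Let $\delta>0$ and let $Y$ be smooth in $\sigma\in[0,1]$. Given $X>0$ and $P$ at $\sigma=0$, the system \eqref{Cinf} has a unique local solution $(X,P)$ that is smooth in $\sigma$.
\end{enumerate}
In both cases, existence on all of $[0,1]$ with positive first component is an open condition on the data, and the solution then depends continuously on the data in $C^1[0,1]$. The data are the initial values, the parameter $\e\ge0$, the prescribed function in the $C^2$ topology and, in case (a), the parameter $\delta\ge0$.
\end{lemma}

\begin{proof}
In case (a) we have $4\varrho v_{\varrho\varrho}+(2n-\delta\varrho)v_\varrho=F+\frac{\delta\kappa}2v$. For bounded $v_\varrho$ this is equivalent to
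\[
v_\varrho=\mathcal K\big[F+\tfrac{\delta\kappa}2v\big],\qquad
\mathcal Kh(\varrho)=\frac14\int_0^1\theta^{\frac n2-1}e^{\delta\varrho(1-\theta)/4}\,h(\theta\varrho)\,d\theta .
\]
In case (b) we have $4\sigma^2X_{\sigma\sigma}+(\delta+(4-2a)\sigma)X_\sigma=f+bX$. For bounded $X_\sigma$ this is equivalent to
\[
X_\sigma=\mathcal K[f+bX],\qquad
\mathcal Kh(\sigma)=\int_0^\infty e^{-\delta\theta}(1+4\sigma\theta)^{\frac a2-1}\,h\Big(\frac\sigma{1+4\sigma\theta}\Big)\,d\theta .
\]
Each operator $\mathcal K$ satisfies $|\mathcal Kh(x)|\le C\sup_{[0,x]}|h|$ and maps $C^j$ into $C^j$ for every $j$. Substitute $F=(qE-wG)/v$, respectively $f=(qP-Yg)/X$, here and in the second equation of the system. This gives a Volterra system for $(v,E)$, respectively $(X,P)$. Picard iteration and Gronwall's inequality yield existence, uniqueness and continuous dependence. A $C^j$ solution has $C^j$ derivatives, so solutions are smooth.
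\end{proof}

We now solve the limit problem, in which $v$ diffuses infinitely fast and $w$ does not diffuse. Both inequalities in \eqref{range} are used here.

\begin{proposition}\label{limit}
If $p>p_*$, then \eqref{C} has an admissible solution for $\delta=\e=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the inner region.} Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. For $\zeta\ge1$ define
\[
k(\zeta)=1-\frac\kappa{2q}+q\int_1^\zeta\theta^p\chi(\theta)\,d\theta .
\]
Then $k>0$, $k_\zeta\ge0$, $k=\zeta^q-\frac\kappa{2q}$ on $[1,2]$, and $k$ is a constant $k_1$ on $[3,\infty)$. Since $\chi$ is nonincreasing,
\begin{equation}\label{kineq}
qk\ge q-\tfrac\kappa2+q\chi(\zeta)(\zeta^q-1)\ge\zeta k_\zeta-\tfrac\kappa2 .
\end{equation}
With $\zeta=v/w$, consider the system
\begin{equation}\label{core}
\Delta v=w^pk_\zeta(\zeta),\qquad -\tfrac12\Lambda w=w^p\big(qk(\zeta)-\zeta k_\zeta(\zeta)\big).
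\end{equation}
Its right side is the gradient of $w^qk(v/w)$, so any solution satisfies \eqref{C} with $E=w^qk(\zeta)$.

For $\zeta\le2$ the system decouples into $\Delta v=qv^p$ and $\Lambda w=\kappa w^p$. Near $r=0$ we take $w=\ell$, and for $v$ the smooth radial solution with $v(0)=1$. Then $\zeta_\varrho(0)=\frac q{2n}+\frac\kappa2>0$. Continue this solution of \eqref{core} to larger $r$. As long as $\zeta>1$ and $0<w<1$, we have $v'>0$ and, by \eqref{kineq},
\[
rw'\le-\kappa w(1-w^{p-1})<0 .
\]
We also have $0\le\Delta v\le C$ and $|rw'|\le Cw$. Hence the solution exists for all $r$, with $\zeta'>0$, $w\to0$ and $\zeta\to\infty$.

For large $r$ we thus have $\zeta\ge3$. There $v$ is harmonic and $Y_\sigma=qk_1Y^p$, so that
\begin{equation}\label{tail}
v=c_0-c_1r^{2-n},\qquad P=k_1Y^q,\qquad \lim_{r\to\infty}Y=Y_*,
\end{equation}
with $c_0,c_1,Y_*>0$. This solution is not yet admissible, because $v$ does not decay.

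\emph{Step 2: a shape for the outer region.} We construct a smooth function $\Phi(\lambda)$, $\lambda\ge0$. Write $Z=\lambda^\kappa\Phi$ and $\dot Z=\lambda Z_\lambda$. On $[0,2]$ take $\Phi$ convex, equal to $1$ on $[0,1]$, with $\Phi(2)\le2$ and
\begin{equation}\label{steep}
a\int_1^2\Phi_\lambda^2\,d\lambda>25\,b .
\end{equation}
Since $a>0$, this is achieved by concentrating the growth of $\Phi$ near $\lambda=2$. On $(0,2]$ we have $\dot Z>0$ and $Z<4$, and $\dot Z\ge\Phi_\lambda$ on $[1,2]$. Continue $Z$ to $\lambda\ge2$ so that $Z\le5$ and $Z$ is a smooth function of $\tau=\lambda^{-2}\in[0,1]$ with $Z_\tau<0$. Set
\[
Q(\lambda)=\frac12\dot Z^2-\frac b2Z^2+a\int_0^\lambda\dot Z^2\,\frac{d\lambda}\lambda .
\]
Then $Q_\tau=Z_\tau\,\mathcal AZ$, where we use that $\mathcal A$ commutes with dilations. Since $\mathcal A\lambda^\kappa=0$, we have $Q=0$ for $\lambda\le1$. For $\lambda\ge2$, \eqref{steep} gives
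\begin{equation}\label{Qpos}
Q\ge\frac a2\int_1^2\Phi_\lambda^2\,d\lambda-\frac{25\,b}2>0 .
\end{equation}

\emph{Step 3: joining the two regions.} Let $R$ be large. Keep the solution of Step 1 for $r\le R$. For $r\ge R$ prescribe
\[
v=c_0\Phi(r/R)-c_1r^{2-n}\chi(r/R),
\]
which continues \eqref{tail} smoothly, and continue $(Y,P)$ by \eqref{givenv}. Put $\lambda=r/R$, $\tau=R^2\sigma$, $X=R^\kappa\hat X$, $P=R^{2\kappa}\hat P$ and $\hat f=\mathcal A\hat X$. For $\tau\in[0,1]$ the system \eqref{givenv} becomes
\[
Y_\tau=R^{2\kappa-2}\,\frac{q\hat P-\hat X\hat f}Y,\qquad
\hat P_\tau=\hat X_\tau\hat f+R^{2\kappa-2}\,\frac{(q\hat P-\hat X\hat f)^2}{Y^2}.
\]
As $R\to\infty$, we have $\hat X\to c_0Z$ in $C^\infty[0,1]$, and the values of $(Y,\hat P)$ at $\tau=1$ tend to $(Y_*,0)$. Moreover $R^{2\kappa-2}\to0$, since $\kappa<1$. By continuous dependence, for large $R$ the solution exists on $[0,1]$, and
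\[
Y\to Y_*,\qquad \hat P\to c_0^2Q\qquad\text{in }C^1[0,1].
\]
Hence, for large $R$, we have $X,Y>0$ and $(X/Y)_\tau<0$ on $[0,1]$. By \eqref{Qpos} we also have $P>0$ for $2R\le r\le\infty$.

It remains to check that $E>0$ for $R\le r\le2R$. There $F=\Delta v\ge0$, because $\Phi$ is convex and nondecreasing. So \eqref{C} gives
\[
(E/w^q)'=w^{-p}(v/w)'F\ge0,
\]
and $E/w^q\ge k_1>0$. Thus $(v,w,E)$ is admissible.
\end{proof}

The perturbation to $\e>0$ is singular for the equation of $w$. We avoid this difficulty by prescribing $w$ and solving for $v$ from both ends.

\begin{theorem}\label{profile1}
Let $p>p_*$. There is $\e_*>0$ such that every $D=\diag(d_1,d_2)$ with $d_2/d_1<\e_*$ has a profile for some model potential of degree $q$.
\end{theorem}

\begin{proof}
Let $(v^0,w^0,E^0)$ be given by Proposition \ref{limit}. By the \emph{state} of a solution we mean the value of $(v,v',E)$ at $r=1$. Let $\xi^0\in\R^3$ be the state of $(v^0,w^0,E^0)$.

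We first build, for $\e=0$, a family of solutions on $1\le r\le\infty$ that realizes all nearby states. Let $(\xi,\delta)$ be close to $(\xi^0,0)$. Solve \eqref{C} on $[1,3]$ with $w=w^0$ and state $\xi$, and call the result $(\tilde v,\tilde E)$. With $\chi$ as in the previous proof, set
\[
v_\xi=\chi\tilde v+(1-\chi)v^0\qquad\text{on }[1,\infty).
\]
Next solve \eqref{givenv} for $\sigma\in[0,1]$, with $v=v_\xi$ and with $(w,E)=(w^0,\tilde E)$ at $r=1$. Call the result $(w_\xi,E_\xi)$. By uniqueness $w_\xi=w^0$ on $[1,2]$, so $w_\xi$ extends smoothly by $w^0$ to $[0,1]$.

The corresponding functions $X_\xi,Y_\xi,P_\xi$ depend continuously on $(\xi,\delta)$ in $C^\infty[0,1]$. They reduce to those of $(v^0,w^0,E^0)$ at $(\xi^0,0)$. Hence there are $\eta,\delta_0>0$ such that they exist and satisfy \eqref{adm} on $1\le r\le\infty$ whenever $0\le\delta\le\delta_0$ and $\xi$ lies in the closed ball $B=\overline B_\eta(\xi^0)$.

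Now apply Lemma \ref{ivp}(a) with $w=w^0$ and the initial values $v^0(0)$, $E^0(0)$. We can fix $\delta\in(0,\delta_0]$ such that, for all small $\e\ge0$, the solution exists and satisfies \eqref{adm} on $0\le r\le1$, and its state $\xi^\e$ obeys
\[
|\xi^\e-\xi^0|\le\eta/2 .
\]

With this $\delta$, apply Lemma \ref{ivp}(b) with $Y=Y_\xi$ and the initial values $X_\xi(0)$, $P_\xi(0)$. For $\e=0$ the solution is $(X_\xi,P_\xi)$, whose state is $\xi$. As $B$ is compact, for all small $\e$ and all $\xi\in B$ the solution exists and satisfies \eqref{adm} on $1\le r\le\infty$. Its state $\Psi_\e(\xi)$ is continuous in $\xi$, and
\[
|\Psi_\e(\xi)-\xi|\le\eta/2 .
\]

The map $\xi\mapsto\xi-\Psi_\e(\xi)+\xi^\e$ sends $B$ into itself. By Brouwer's theorem, $\Psi_\e(\xi)=\xi^\e$ for some $\xi\in B$. For this $\xi$ the inner and outer solutions solve the same regular system, with prescribed function $w_\xi$, and have the same state. They therefore join to an admissible solution. This works for every sufficiently small $\e>0$, and Lemma \ref{potential} finishes the proof.
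\end{proof}

\section{Self-similar profiles for an arbitrary ratio of the diffusion coefficients}\label{s:any}

We turn to the setting of Theorem \ref{main2}. Normalize $d_1=1$ and $d_2=d\ne1$, and put
\[
L_d=d\Delta-\tfrac12r\partial_r,\qquad \mathcal L=L_1-\frac{n-1}{r^2},
\]
acting on radial functions. If $\phi\in\mathcal S$, then $\jr^2L_d\phi\in\mathcal S$.

The inequality $d\neq1$ enters only through the following lemma. It expresses the failure of the maximum principle for a sum of two heat operators, which also underlies \cite{PS}.

\begin{lemma}\label{twoheat}
There are $\phi_1,\phi_2\in\mathcal S$ with $\jr^2(L_1\phi_1+L_d\phi_2)\ge\frac14$.
\end{lemma}

\begin{proof}
We have $\jr^2L_1\jr^{-2}\to1$ as $r\to\infty$, and $-\Delta\jr^{2-n}=n(n-2)\jr^{-n-2}$. So for a large constant $K$,
\[
L_1\jr^{-2}-K\Delta\jr^{2-n}\ge\tfrac12\jr^{-2}\qquad\text{for all }r .
\]
Let $\phi=\frac K{d-1}\chi(r/R)\jr^{2-n}$, with $\chi$ as before. Take $\phi_1=\jr^{-2}+\phi$ and $\phi_2=-\phi$. Then
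\[
L_1\phi_1+L_d\phi_2=L_1\jr^{-2}-K\Delta\big(\chi(r/R)\jr^{2-n}\big).
\]
The last term is $O(R^{-n})$ for $2R\le r\le3R$ and vanishes for $r\ge3R$. Since $n>2$, the claim follows for large $R$.
\end{proof}

For $0<\nu\le2$ define
\[
\rho=\rho_\nu=\Big(\frac s{\nu(1-s)+s^3}\Big)^{1/2},\qquad
\omega_\nu=-\jr^2\,\frac{\mathcal L\rho}\rho,\qquad e_\nu=\omega_\nu\,\partial_s(\rho^2).
\]
Here $\rho/r$ is smooth and positive in $\varrho$ near $r=0$, and $\rho$ is smooth and positive in $\sigma$ near $r=\infty$. It follows that $\omega_\nu,e_\nu\in\mathcal S$. With $\mu_0=r^{2n-2}e^{-r^2/2}$, set
\[
I(\nu)=-\int_0^\infty\mu_0\,\rho'\mathcal L\rho\,dr=\int_0^\infty\mu_0\,r\jr^{-6}e_\nu\,dr .
\]

\begin{lemma}\label{balance}
For $0<\nu<2$ the function $e_\nu$ has exactly one zero in $[0,1]$. This zero is simple, and $e_\nu>0$ at $s=0$, $e_\nu<0$ at $s=1$. There are $0<\nu_-<\nu_+<2$ with $I(\nu_-)<0<I(\nu_+)$.
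\end{lemma}

\begin{proof}
We have $\rho=(A^{-2}+B^{-2})^{-1/2}$ with $A=r/\sqrt\nu$ and $B=1+r^{-2}$, and
\[
\mathcal LA=-\tfrac12A,\qquad \mathcal LB=-(n-2)r^{-2}-3(n-3)r^{-4}\le-\jr^{-2}B .
\]
The function $(A^{-2}+B^{-2})^{-1/2}$ is concave, increasing in each variable and homogeneous of degree one. Hence $\mathcal L\rho\le-\frac12\jr^{-2}\rho$, that is, $\omega_\nu\ge\frac12$. The claims on $e_\nu$ now follow from
\[
\partial_s(\rho^2)=\frac{\nu-2s^3}{(\nu(1-s)+s^3)^2}.
\]
The same formula gives $I(2)>0$, so $I(\nu_+)>0$ for $\nu_+$ close to $2$.

Since $\mu_0\rho'\mathcal L\rho=\frac12\big(\mu_0(\rho')^2\big)'-(n-1)r^{-2}\mu_0\rho\rho'$, integration by parts gives
\[
I(\nu)=-\frac{n-1}2\int_0^\infty(r^{-2}\mu_0)'\,\rho^2\,dr .
\]
The weight $(r^{-2}\mu_0)'$ is first positive and then negative, and it has integral zero. As $\nu\downarrow0$, $\rho^2$ increases to $s^{-2}$, which is strictly decreasing in $r$. So the last integral tends to a limit in $(0,\infty]$, and $I(\nu)<0$ for small $\nu$.
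\end{proof}

\begin{theorem}\label{profile2}
Let $m=n+3$ and $D=\diag(1,\dots,1,d)$ with $d\ne1$. For all sufficiently large $p$, the matrix $D$ has a profile for some model potential of degree $q$.
\end{theorem}

\begin{proof}
Write $u=(h,z,w)\in\mathbb C\times\R^n\times\R$, where $w$ has diffusion coefficient $d$. Let $\eta=\sqrt\kappa$, which is small, and let $\nu\in[\nu_-,\nu_+]$. We look for a profile of the form
\[
U=\ell\,\Big((1+\eta\phi_1)e^{i\vartheta},\ \eta^{3/4}\rho_\nu\frac yr,\ 1+\eta\phi_2\Big),\qquad\vartheta\in\mathcal S .
\]
This map is smooth on $\R^n$. Put $F=D\Delta U-\frac12\Lambda U$ and $E=\frac1q\,U\cdot F$. As in \eqref{C}, we have to arrange that $E'=U'\cdot F$ and $E>0$.

\emph{Step 1: the equation for $\vartheta$.} Let $\hat U=\ell\,\Theta$ and $\hat F=\ell^p\,\Xi$ be the values of $U$ and $F$ for $\vartheta=0$, and let $\gamma=|h|^2(\vartheta')^2$. A direct computation gives
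\[
U\cdot F=\hat U\cdot\hat F-\gamma,\qquad
U'\cdot F=\hat U'\cdot\hat F+\frac12\gamma'+\Big(\frac{n-1}r-\frac r2\Big)\gamma .
\]
So, with $c=\frac12+\frac1q$, the equation $E'=U'\cdot F$ is the linear equation
\begin{equation}\label{gamma}
c\gamma'+\Big(\frac{n-1}r-\frac r2\Big)\gamma=S,\qquad
S=\ell^q\Big(\frac1q(\Theta\cdot\Xi)'-\Theta'\cdot\Xi\Big).
\end{equation}
In the rest of the proof, $O(\eta^j)$ denotes an element of $\mathcal S$ whose $C^i[0,1]$ norms are at most $C_i\eta^j$, uniformly in $\nu$. Since $\ell'/\ell=-\kappa r\jr^{-2}$ and $\Lambda\ell=\kappa\jr^{-2}\ell$, we have
\[
\Xi=\Big(\eta\jr^2L_1\phi_1+O(\eta^2),\ -\eta^{3/4}\big(\omega_\nu+O(\eta^2)\big)\rho_\nu\frac yr,\ \eta\jr^2L_d\phi_2+O(\eta^2)\Big).
\]
Using $1/q\le\eta^2$ and $s'=2r\jr^{-4}$, we obtain
\begin{align}
\Theta\cdot\Xi&=\eta\jr^2(L_1\phi_1+L_d\phi_2)+O(\eta^{3/2}),\label{ThXi}\\
S&=\eta^{3/2}\,\ell^q\,r\jr^{-4}\big(e_\nu+O(\eta^{1/2})\big).\label{Sform}
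\end{align}

\emph{Step 2: a positive solution.} The integrating factor of \eqref{gamma} is $\mu=r^{(n-1)/c}e^{-r^2/(4c)}$. As $\kappa\to0$ we have $\mu\to\mu_0$ and $\ell^q\to\jr^{-2}$. Hence $\eta^{-3/2}\int_0^\infty\mu S\,dr\to I(\nu)$. By Lemma \ref{balance} and the intermediate value theorem, for small $\kappa$ we can choose $\nu\in[\nu_-,\nu_+]$ with $\int_0^\infty\mu S\,dr=0$. For small $\kappa$, the last factor in \eqref{Sform} also has the sign pattern of $e_\nu$ described in that lemma. Therefore
\[
\gamma=\frac1{c\mu}\int_0^r\mu S\,dr=-\frac1{c\mu}\int_r^\infty\mu S\,dr
\]
solves \eqref{gamma} and is positive for $0<r<\infty$. After changes of variables these formulas read
\begin{align*}
\gamma(r)&=\frac rc\int_0^1\theta^{\frac{n-1}c}e^{\frac{r^2(1-\theta^2)}{4c}}S(\theta r)\,d\theta\\
&=-\frac1{2c}\int_0^\infty\Big(1+\frac\theta{r^2}\Big)^{\frac{n-1}{2c}}e^{-\frac\theta{4c}}\,\frac{S(\sqrt{r^2+\theta})}{\sqrt{r^2+\theta}}\,d\theta .
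\end{align*}
Insert \eqref{Sform}, and use the first formula near $r=0$ and the second near $r=\infty$. This gives
\[
\gamma=\eta^{3/2}\ell^2r^2\jr^{-8}\,\Gamma,\qquad \Gamma\in\mathcal S,\quad 0<\Gamma\le C\ \text{ on }[0,1],
\]
with $C$ independent of $\kappa$. We can thus define $\vartheta\in\mathcal S$ by $\vartheta(0)=0$ and
\[
\partial_s\vartheta=\frac{\eta^{3/4}\sqrt\Gamma}{2(1+\eta\phi_1)}>0 .
\]
For small $\kappa$ the range of $\vartheta$ lies in $[0,1]$. Moreover $E/\ell^q\in\mathcal S$, and \eqref{ThXi} and Lemma \ref{twoheat} give
\[
qE=\ell^q\,\Theta\cdot\Xi-\gamma\ge\big(\tfrac14\eta-C\eta^{3/2}\big)\ell^q\ge\tfrac18\eta\,\ell^q .
\]

\emph{Step 3: the potential.} Write $F=(F_h,F_z,F_w)$. Along $U$ define
\[
k_0=\frac E{|h|^q},\qquad k_1=\frac{F_w}{|h|^p},\qquad j_1=\frac w{|h|},\qquad j_2=\frac{|z|^2}{|h|^2},
\]
and define $k_2$ by $F_z=2k_2|h|^{p-1}z$. These five functions belong to $\mathcal S$. We may therefore regard them as smooth functions of $\vartheta=\arg h$, and extend them to a slightly larger interval. The function
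\[
|h|^q\Big[k_0(\vartheta)+k_1(\vartheta)\Big(\frac w{|h|}-j_1(\vartheta)\Big)+k_2(\vartheta)\Big(\frac{|z|^2}{|h|^2}-j_2(\vartheta)\Big)\Big]
\]
is homogeneous of degree $q$. It is smooth and positive near the closure of $\{U(y)/|U(y)|:y\in\R^n\}$. Joining it to $|u|^q$ with a cut-off function on the unit sphere, we get a model potential $W_\infty$ that agrees with it near this set.

By construction $W_\infty(U)=E$, and the $z$ and $w$ components of $\nabla W_\infty(U)-F$ vanish. By Euler's identity and the chain rule, $\nabla W_\infty(U)-F$ is orthogonal to $U$ and $U'$. Since $h$ and $h'$ are independent over $\R$ for $r>0$, the $h$ component vanishes as well. So $U$ is a profile.
\end{proof}

\section{Localization of the profile and finite time blow-up}\label{s:loc}

It remains to pass from a profile to compactly supported data. We use stability up to finitely many directions, which is a standard approach to self-similar blow-up; see \cite{CRS} for the scalar focusing heat equation. No information on the unstable eigenvalues is needed.

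Let $U$ be a profile for $D$ and $W_\infty$, with $p>3$. Put $\beta=\kappa/2=1/(p-1)$ and $K(y)=\nabla^2W_\infty(U(y))$, so that $|K|\le C\jr^{-2}$. Let $\mathcal X$ be the space of continuous maps $\R^n\to\R^m$ vanishing at infinity, with norm $\|\phi\|=\max_i\|\phi_i\|_\infty$. For $\mu>0$, let $\mathcal X_\mu$ consist of the continuous maps $\phi:[0,\infty)\to\mathcal X$ with
\[
\|\phi\|_\mu=\sup_{\tau\ge0}e^{\mu\tau}\|\phi(\tau)\|<\infty .
\]
We consider mild solutions of
\begin{equation}\label{lin}
\phi_\tau=D\Delta\phi-\tfrac12\Lambda\phi-K\phi+\mathcal N .
\end{equation}

\begin{lemma}\label{linear}
There are $\mu\in(0,\beta)$, $C_2\ge1$ and a finite dimensional space $\mathcal E\subset C_c^\infty(\R^n;\R^m)$ with the following property. To each $\phi_*\in\mathcal X$ and $\mathcal N\in\mathcal X_\mu$ one can assign, linearly, a solution $\phi$ of \eqref{lin} such that
\[
\phi(0)\in\phi_*+\mathcal E,\qquad \|\phi\|_\mu\le C_2\big(\|\phi_*\|+\|\mathcal N\|_\mu\big).
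\]
\end{lemma}

\begin{proof}
The operator $D\Delta-\frac12\Lambda$ generates the strongly continuous semigroup
\[
(\mathcal T_0(\tau)\phi)(y)=e^{-\beta\tau}\big(e^{(1-e^{-\tau})D\Delta}\phi\big)(e^{-\tau/2}y)
\]
on $\mathcal X$, and $\|\mathcal T_0(\tau)\|\le e^{-\beta\tau}$. The semigroup $\mathcal T$ of the bounded perturbation by $-K$ satisfies
\[
\mathcal T(1)-\mathcal T_0(1)=-\int_0^1\mathcal T(1-\theta)K\mathcal T_0(\theta)\,d\theta .
\]
Fix $\theta_0>0$. By the decay of $K$ and the Arzel\`a--Ascoli theorem, the functions $K\mathcal T_0(\theta)\phi$ with $\theta_0\le\theta\le1$ and $\|\phi\|\le1$ lie in a compact subset of $\mathcal X$. So the integral over $[\theta_0,1]$ is a compact operator, and the remainder has norm $O(\theta_0)$. Thus $\mathcal T(1)-\mathcal T_0(1)$ is compact.

By the analytic Fredholm theorem, the spectrum of $\mathcal T(1)$ in $\{|\zeta|>e^{-\beta}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\mu\in(0,\beta)$ so that it misses the circle $|\zeta|=e^{-\mu}$. Let $\Pi$ be the spectral projection for the part outside this circle. Then $\Pi$ has finite rank and commutes with $\mathcal T$, and $\mathcal T$ extends to a group on its range. For some $\alpha>0$ and all $\tau\ge0$,
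\[
\|\mathcal T(\tau)(I-\Pi)\|\le Ce^{-(\mu+\alpha)\tau},\qquad \|\mathcal T(-\tau)\Pi\|\le Ce^{(\mu-\alpha)\tau}.
\]
Since $C_c^\infty$ is dense in $\mathcal X$, it has a subspace $\mathcal E$ that $\Pi$ maps isomorphically onto the range of $\Pi$. Define $\phi(0)\in\phi_*+\mathcal E$ by the condition $\Pi\phi(0)=-\int_0^\infty\mathcal T(-\theta)\Pi\mathcal N(\theta)\,d\theta$. Duhamel's formula then becomes
\begin{multline*}
\phi(\tau)=\mathcal T(\tau)(I-\Pi)\phi(0)+\int_0^\tau\mathcal T(\tau-\theta)(I-\Pi)\mathcal N(\theta)\,d\theta\\
-\int_\tau^\infty\mathcal T(\tau-\theta)\Pi\mathcal N(\theta)\,d\theta,
\end{multline*}
and the estimate follows.
\end{proof}

\begin{theorem}\label{localize}
Let $p>3$, let $U$ be a profile for $D$ and $W_\infty$, and let $W$ be modelled on $W_\infty$. Fix $x_0\in\Omega$. For every sufficiently small $T>0$ there is $u_0\in C_c^\infty(\Omega;\R^m)$ whose solution, extended by zero outside $\Omega$, satisfies
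\begin{equation}\label{conv}
\sup_{y\in\R^n}\Big|(T-t)^\beta u\big(x_0+y\sqrt{T-t},\,t\big)-U(y)\Big|\le C(T-t)^\mu,\qquad 0\le t<T .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $x_0=0$ and $B_{R}(0)\subset\Omega$ for a fixed $R>0$. We use the variables
\[
y=\frac x{\sqrt{T-t}},\qquad \tau=\log\frac T{T-t}.
\]
Take $\psi\in C_c^\infty(B_1)$ with $\psi=1$ on $B_{1/2}$, and set $\phi_*=-\big(1-\psi(\sqrt T\,y/R)\big)U$. Then $\|\phi_*\|\le C_3T^\beta$. Let $M=2C_2C_3$ and
\[
\mathcal B=\big\{\phi\in\mathcal X_\mu:\ \|\phi\|_\mu\le MT^\beta,\ \phi(0)\in\phi_*+\mathcal E\big\}.
\]
This set is closed, and it contains $e^{-\beta\tau}\phi_*$. For $\phi\in\mathcal B$ define
\[
\tilde u(x,t)=(T-t)^{-\beta}\big(U(y)+\phi(y,\tau)\big).
\]
If $T$ is small, then $\tilde u(\cdot,0)\in C_c^\infty(B_R)$ for every $\phi\in\mathcal B$. Below, $C$ is independent of $T$ and $\phi$.

\emph{Step 1: the boundary correction.} If $\Omega=\R^n$, put $h=0$. Otherwise let $h$ be the continuous function on $\R^n\times[0,T)$ that equals $\tilde u$ for $x\notin\Omega$, solves $h_t=D\Delta h$ in $\Omega$, and vanishes at $t=0$. Put $H(y,\tau)=(T-t)^\beta h(x,t)$. For $x\notin\Omega$ we have
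\[
|\tilde u(x,t)|\le C\big(1+(T-t)^{-\beta}e^{-\mu\tau}\|\phi\|_\mu\big),
\]
and the right side is nondecreasing in $t$, because $\mu<\beta$. We apply the maximum principle to each component $h_i$. As barriers we use multiples of $1$ and of $(|x|^2+2nd_it)/R^2$. The latter function solves the equation of $h_i$, is at least $1$ outside $\Omega$, and is at most $CT\jr^2$. This gives
\begin{equation}\label{H}
|H|\le C\big(T^\beta+\|\phi\|_\mu\big)\,e^{-\mu\tau}\min\{1,T\jr^2\}.
\end{equation}
In the same way, two elements $\phi^1,\phi^2\in\mathcal B$ give
\begin{equation}\label{Hdiff}
|H^1-H^2|\le C\|\phi^1-\phi^2\|_\mu\,e^{-\mu\tau}\min\{1,T\jr^2\}.
\end{equation}

\emph{Step 2: the fixed point.} We shall solve
\begin{equation}\label{whole}
\tilde u_t=D\Delta\tilde u-W_u(\tilde u-h)\qquad\text{in }\R^n\times(0,T).
\end{equation}
The map $V=\nabla W-\nabla W_\infty$ is bounded and Lipschitz, and $V(0)=0$. With $\varphi=\phi-H$, equation \eqref{whole} is \eqref{lin} with
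\begin{multline*}
\mathcal N[\phi]=KH-\big[\nabla W_\infty(U+\varphi)-\nabla W_\infty(U)-K\varphi\big]\\
-(T-t)^{\beta+1}V\big((T-t)^{-\beta}(U+\varphi)\big).
\end{multline*}
Since $|K|\le C\jr^{-2}$, the bounds \eqref{H} and \eqref{Hdiff} show that the first term gains a factor $T$. The bracket is quadratic in $\varphi$, since $\nabla W_\infty\in C^2$. The last term is bounded by $C(T-t)^{\beta+1}$, and its Lipschitz constant in $\varphi$ is at most $CT$. Hence $\mathcal N$ maps $\mathcal B$ into $\mathcal X_\mu$, with
\begin{align*}
\|\mathcal N[\phi]\|_\mu&\le C(T+T^\beta)\,T^\beta,\\
\|\mathcal N[\phi^1]-\mathcal N[\phi^2]\|_\mu&\le C(T+T^\beta)\,\|\phi^1-\phi^2\|_\mu .
\end{align*}
Consider the map that sends $\phi$ to the solution given by Lemma \ref{linear} for the data $(\phi_*,\mathcal N[\phi])$. For small $T$ it is a contraction of $\mathcal B$ into itself. Its fixed point gives a mild solution $\tilde u$ of \eqref{whole}.

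The function $u=\tilde u-h$ is continuous, bounded on $\R^n\times[0,T']$ for $T'<T$, and zero outside $\Omega$. It solves \eqref{AC} in $\Omega$ in the sense of distributions. By parabolic regularity and uniqueness, it is the classical solution with $u_0=\tilde u(\cdot,0)$. Finally $(T-t)^\beta u=U+\varphi$ and $\|\varphi\|_\mu\le CT^\beta$, which gives \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and Theorem \ref{main2}]
Theorems \ref{profile1} and \ref{profile2} provide a model potential and a profile $U$ in the respective settings, with $p>3$ in both. Theorem \ref{localize} then gives a solution of \eqref{AC} with $u_0\in C_c^\infty(\Omega;\R^m)$ that satisfies \eqref{conv}. In particular
\[
(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}\to\|U\|_{L^\infty}>0\qquad\text{as }t\uparrow T,
\]
which is \eqref{rate}.
\end{proof}

\end{document}
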